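\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\QG}{\mathrm{QG}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\id}{id}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

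\begin{document}

\title[Universality for orbifold degenerations]
{Universality for Orbifold Degenerations of Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to smooth factors, all the deformation spaces of Wahl degenerations of rational surfaces, together with their boundary divisors. A germ defined over $\qq$ occurs if and only if it can be cut out by equations whose differentials are independent away from the boundary. In particular, every reduced equidimensional singularity over $\qq$ appears on the closure of the locus of smooth rational surfaces, already at a surface with one singular point. Every singularity over $\qq$ appears on an equisingular stratum, and smoothability is not preserved by equisingular deformations. We also show that every rational surface with cyclic quotient singularities is dominated by a Wahl degeneration with the same canonical ring. Thus the combinatorial classifications known for the plane, for Hirzebruch surfaces and for del Pezzo surfaces have no analogue for all rational surfaces. The main tool is an antiflip of a chain of rational curves, computed over the whole versal deformation.
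\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The mildest singular limits of a smooth surface have quotient singularities and lie in a $\qq$-Gorenstein family. They form the first boundary strata of the moduli spaces of Koll\'ar and Shepherd-Barron \cite{KSB88} and of Hacking \cite{Hac04}. To understand that boundary one needs to know which limits exist and how they deform.

For rational surfaces the subject goes back to B\u{a}descu \cite{Bad86} and Manetti \cite{Man91}. Hacking and Prokhorov proved that the orbifold limits of $\pp^2$ are governed by Markov triples \cite{HP10}. Prokhorov bounded the number of non-Du Val points on a del Pezzo limit \cite{Pro15}, and Urz\'ua and Z\'u\~niga described the Wahl singularities which occur in each positive degree \cite{UZ25}. Z\'u\~niga showed that the orbifold limits of Hirzebruch surfaces are partial smoothings of toric surfaces \cite{Zun26}. Moraga and Z\'u\~niga obtained toric degenerations for the Fano orbifold limits of del Pezzo surfaces, outside an explicit bounded family \cite{MZ26}. In all these cases the limit is unobstructed, so its deformation space is smooth, and the answer is expressed through continued fractions or polygons. The classification for arbitrary rational surfaces is singled out as open in the introduction of \cite{Zun26}.

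In this article we find all the deformation spaces which occur in that general problem. The answer shows that the problem is wild.

We use the language of $W$-surfaces, see Subsection~\ref{ss:wahl}. A \emph{Wahl degeneration of a rational surface} is a normal projective surface $X$, with only Wahl singularities, which has a $\qq$-Gorenstein smoothing with rational general fiber. The smooth fibers need not be isomorphic to each other. As in \cite{Zun26}, no positivity is imposed on $-K_X$.

\subsection{Deformation spaces of the central fibers}

Let $P_1,\dots,P_s$ be the singular points of $X$, and let $\Def^{\QG}(X)$ be the base of its miniversal $\qq$-Gorenstein deformation. Each $P_j$ has one local deformation parameter $t_j$. We call $\Delta_j=\{t_j=0\}\subset\Def^{\QG}(X)$ the \emph{boundary divisor} of $P_j$, although it may contain components of $\Def^{\QG}(X)$. The smooth fibers are the fibers over the complement of $\bigcup_j\Delta_j$.

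An \emph{$s$-marked germ} is a complex analytic germ with an ordered list of $s$ subgerms, each defined by one equation. Two marked germs have the same \emph{type} if they become isomorphic after multiplying them by smooth germs. An $s$-marked germ is \emph{admissible} if it has the form
\[
Z=\{a_1=\dots=a_k=0\}\subset(\cc^d,o),\qquad \Delta_j=Z\cap\{h_j=0\},
\]
where the $a_i$ and the $h_j$ are polynomials with rational coefficients vanishing at $o\in\cc^d$, and where the following conditions hold:
\begin{itemize}
\item the function $h_1\cdots h_s$ is not nilpotent on the germ $Z$;
\item the differentials $da_1,\dots,da_k$ are linearly independent at every point of $Z\setminus\bigcup_j\Delta_j$ near $o$.
\end{itemize}
We allow $k=0$. Nothing is required along the boundary.

\begin{introthm}\label{ithm:main}
Let $s\geq1$. For a type of $s$-marked germs the following are equivalent.
\begin{enumerate}
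\item[\textnormal{(i)}] It is the type of $(\Def^{\QG}(X);\Delta_1,\dots,\Delta_s)$ for a Wahl degeneration $X$ of a rational surface with exactly $s$ singular points.
\item[\textnormal{(ii)}] It is the type of an admissible germ.
\end{enumerate}
\end{introthm}

The implication from (i) to (ii) says that the moduli problem is defined over $\qq$ and that smooth rational surfaces are unobstructed. The content of the theorem is that there is no other constraint.

\subsection{Smoothing components and equisingular strata}

The \emph{smoothing locus} of $X$ is the reduced closure of the set of smooth fibers in $\Def^{\QG}(X)$. The \emph{equisingular stratum} is $\bigcap_j\Delta_j$. By a \emph{singularity over $\qq$} we mean the germ of a scheme of finite type over $\qq$ at a complex point.

\begin{introthm}\label{ithm:murphy}
Each of the following is realized by Wahl degenerations $X$ of rational surfaces.
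\begin{enumerate}
\item[\textnormal{(i)}] The surface $X$ has one singular point, and its smoothing locus has the type of any given reduced equidimensional singularity over $\qq$.
\item[\textnormal{(ii)}] The space $\Def^{\QG}(X)$ is smooth, and the equisingular stratum has the type of any given singularity over $\qq$.
\item[\textnormal{(iii)}] The surface $X$ has one singular point, and it has arbitrarily small equisingular deformations which admit no $\qq$-Gorenstein smoothing.
\end{enumerate}
\end{introthm}

Part (i) is optimal, since a smoothing locus is equidimensional by Theorem~\ref{ithm:main}. In (ii) every member of the stratum is again a degeneration of a rational surface. Hence the moduli of such degenerations with prescribed singularities satisfy Murphy's law in the sense of Vakil \cite{Vak06}, over $\cc$. An equisingular deformation preserves the Picard lattice of the minimal resolution, its canonical class and the classes of the exceptional curves. By (iii), no criterion in terms of these data can decide whether a surface is a degeneration of a rational surface.

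\subsection{Contractions of the central fibers}

The wildness comes from the birational geometry of $X$. Although the general fiber is rational, the canonical class of $X$ can be big.

\begin{introthm}\label{ithm:models}
Let $V$ be a normal projective rational surface with $s\geq1$ singular points, all of them cyclic quotient singularities. Then there are a Wahl degeneration $X$ of a rational surface, with exactly $s$ singular points, and a birational morphism $\pi\colon X\to V$ such that $K_X-\pi^*K_V$ is effective and exceptional. In particular, $X$ and $V$ have the same canonical ring.
\end{introthm}

The theorem applies to every singular log del Pezzo surface with cyclic quotient singularities. It also applies to rational surfaces with nef and big canonical class, such as the one of Lee and Park \cite{LP07}.

\subsection{The unobstructed range}

Our last result locates the degree at which complements and toric degenerations, the tools of \cite{Zun26,MZ26}, can fail for numerical reasons. Part (i) is a small extension of \cite[Proposition~3.1]{HP10}.

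\begin{introthm}\label{ithm:range}
\leavevmode
\begin{enumerate}
\item[\textnormal{(i)}] Let $X$ be a Wahl degeneration of a rational surface. If $K_X$ is not pseudo-effective, then $\Def^{\QG}(X)$ is smooth and $t_1,\dots,t_s$ are part of a coordinate system. The hypothesis holds whenever $K_X^2\geq0$.
\item[\textnormal{(ii)}] For each integer $d\leq-1$ there is a Wahl degeneration $X$ of a rational surface, with $K_X^2=d$ and one singular point, such that $K_X$ is $\qq$-linearly equivalent to a nonzero effective divisor. Such an $X$ has $|-nK_X|=\emptyset$ for all $n>0$, and it has no flat projective degeneration to a normal toric surface.
\end{enumerate}
\end{introthm}

The surfaces which prove Theorem~\ref{ithm:main} have unbounded Picard rank. We do not classify the degenerations of a fixed negative degree.

\subsection{Antiflips of chains}

Following Vakil \cite{Vak06}, we start from a blow-up $Y$ of $\pp^2$ along a line arrangement of the kind used by Mn\"ev \cite{Mne88}. The surface $Y$ is unobstructed, and the equations of the arrangement become visible only when its lines are required to deform. Vakil achieves this with a branched cover, whose deformations are of general type. Here the general fiber has to stay rational, so we cannot keep the lines. We keep them only to high order along the boundary.

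To do so we join the lines into a chain and apply \emph{antiflips}, see Definition~\ref{def:antiflip}. Each antiflip creates one Wahl singularity. The key point is Corollary~\ref{cor:iterated}: in every $\qq$-Gorenstein deformation of the new surface, the chosen lines survive modulo $(t_1\cdots t_s)^\nu$, where $\nu$ is as large as we wish. A version of Tougeron's implicit function theorem removes the error.

On central fibers the antiflip is not new. Its combinatorics is that of the slides of \cite{UZ25}, and it reverses a sequence of flips from \cite[Section~2]{Urz16b}, which belong to the theory of \cite{HTU17}. A closely related degeneration appears in \cite[Proposition~3.14]{Zun26}, where a blown-up point collides with a singular point. Urz\'ua used Wahl degenerations built on lines in general position, in an unobstructed setting, to deform plane curves \cite[Section~4]{Urz16a}. What we add is the computation over the whole versal base, including its nonreduced structure, and its use in obstructed situations.

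\subsection*{Organization of the paper}

Section~\ref{sec:prelim} fixes our conventions on deformations. Section~\ref{sec:local} contains the toric computation of antiflips. In Section~\ref{sec:global} we carry it over to projective surfaces and prove Theorem~\ref{ithm:models}. In Section~\ref{sec:univ} we realize all admissible germs and deduce Theorem~\ref{ithm:murphy}. Section~\ref{sec:constraints} completes the proof of Theorem~\ref{ithm:main} and proves Theorem~\ref{ithm:range}.

\section{Preliminaries}\label{sec:prelim}

The ground field is $\cc$. The letter $\Lambda$ denotes an Artin local $\cc$-algebra with residue field $\cc$ and maximal ideal $\mathfrak m_\Lambda$. A \emph{base} is the formal spectrum $B$ of a complete Noetherian local $\cc$-algebra $\oo_B$ with residue field $\cc$. Its tangent space is $T_B$.

\subsection{Wahl singularities and $W$-surfaces}\label{ss:wahl}

A \emph{Wahl singularity} of index $n\geq2$ is a cyclic quotient singularity $\frac1{n^2}(1,na-1)$ with $\gcd(n,a)=1$. Its miniversal $\qq$-Gorenstein deformation is
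\begin{equation}\label{eq:wahl}
\{xy=z^n+t\}\subset\tfrac1n(1,-1,a)\times\cc_t,
\end{equation}
see \cite{KSB88} and \cite[Section~3]{Hac04}. We call $t$ the \emph{local parameter}. Over any base the ideal $(t)$ is intrinsic, because it defines the scheme-theoretic image of the relative singular locus of the index one cover. The minimal resolution is a chain of curves with self-intersections $-e_1,\dots,-e_r$, where $\sum e_i=3r+1$. Passing to it lowers $K^2$ by $r$.

A \emph{$W$-surface} is a $\qq$-Gorenstein smoothing, over a smooth curve germ, of a normal projective surface $X$ with only Wahl singularities. The numbers $K^2$ and $h^i(\oo)$ are constant in such a family. If $X$ has $s$ singular points, there is an exact sequence
\begin{equation}\label{eq:locglob}
0\to H^1(X,T_X)\to T^1_{\QG,X}\to\cc^s\to H^2(X,T_X)\to T^2_{\QG,X}\to0,
\end{equation}
and $\Def^{\QG}(X)$ is cut out in $T^1_{\QG,X}$ by $\dim T^2_{\QG,X}$ equations \cite[Section~3]{Hac04}.

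\subsection{Formal deformations and blowing down}

We write $\cD_V$ for the groupoid of deformations of a scheme or formal scheme $V$ over the rings $\Lambda$, and $\cD^{\QG}_V$ for the $\qq$-Gorenstein ones. We use two standard facts about these groupoids. Let $T^1$ be the space of first order deformations. First, let $\Lambda\to\Lambda'$ be a small extension with kernel $J$. Then the isomorphism classes of liftings of a given deformation over $\Lambda'$ form a torsor under $T^1\otimes J$, if there are any. Second, a morphism $B\to\cD$ from a smooth base is smooth when $T_B\to T^1$ is surjective. If this map is bijective, we call $B$ a \emph{hull}.

Let $V\to\bar V$ be a proper birational morphism of normal surfaces, and assume that $\bar V$ has rational singularities. The direct image of the structure sheaf of a deformation of $V$ is a deformation of $\bar V$, its \emph{blow-down} \cite[Theorem~1.4]{Wah76}. The same holds for formal completions.

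\begin{lemma}\label{lem:glue}
Suppose that $V\to\bar V$ is an isomorphism outside a finite set $F\subset\bar V$. Denote by a hat the completion along $F$ or along its preimage. Then blowing down and completing give an equivalence
\[
\cD_V\simeq\cD_{\bar V}\times_{\cD_{\widehat{\bar V}}}\cD_{\widehat V}.
\]
\end{lemma}

\begin{proof}
Take an object on the right, with deformations $\bar{\mathcal V}$ and $\widehat{\mathcal V}$. A relatively ample line bundle lifts to $\widehat{\mathcal V}$, since the exceptional locus is a curve. By Grothendieck's existence theorem, $\widehat{\mathcal V}$ comes from a projective scheme over the completed local rings of $\bar{\mathcal V}$. By flatness its structure map is an isomorphism away from $F$. Artin's theorem on dilatations \cite[Theorem~3.2]{Art70} says that such a formal modification is the completion of a modification $\mathcal V\to\bar{\mathcal V}$, unique up to unique isomorphism. Flatness of $\mathcal V$ over $\Lambda$ can be checked on the completion and away from $F$. This gives the inverse functor.
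\end{proof}

\subsection{Rational curves in a deformation}

Let $C\cong\pp^1$ lie in the smooth locus of a surface $V$, with $C^2=-c\leq-2$ and normal bundle $\cN_C$. Consider a deformation of $V$ over a base $B$. Since $H^0(\cN_C)=0$, a lifting of $C$ is unique when it exists. Hence the locus over which $C$ lifts is defined by an ideal $I_C\subset\oo_B$. Its tangent space is the kernel of the first order obstruction map
\[
\delta_C\colon T_B\to H^1(C,\cN_C)\cong\cc^{c-1}.
\]
Both $I_C$ and $\delta_C$ are compatible with base change.

For $p\in C$, the kernel of $H^1(\cN_C)\to H^1(\cN_C(p))$ is a line. We write $\kappa_p$ for any generator of it. Since $H^1(\oo_{\pp^1}(-1))=0$, we have
\begin{equation}\label{eq:vandermonde}
\kappa_{p_1},\dots,\kappa_{p_{c-1}}\text{ form a basis of }H^1(\cN_C)\text{ if the points $p_i$ are distinct.}
\end{equation}

\subsection{Perturbation of equations}

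The next lemma is a variant of Tougeron's implicit function theorem \cite{Tou72}.

\begin{lemma}\label{lem:tougeron}
Let $a=(a_1,\dots,a_k)$ and $h$ be polynomials in $x=(x_1,\dots,x_d)$ vanishing at $o$. Let $\oo$ be a power series ring in $x-o$ and some further variables. Suppose that $h^q$, with $q\geq1$, lies in the ideal of $\oo$ generated by the $a_i$ and the $k\times k$ minors of the Jacobian matrix $Da$. Then for every $\psi\in\oo^k$ there is an automorphism of $\oo$, congruent to the identity modulo $h^2$, which maps the ideal $(a)$ onto the ideal $(a-h^{2q+1}\psi)$.
\end{lemma}

\begin{proof}
View $a$ and $\psi$ as columns. By Cramer's rule there are a $d\times k$ matrix $B$ and a row $c$ with $Da\cdot B=(h^q-ca)\id$. For a column $v\in\oo^k$, Taylor's formula gives
\[
a(x+h^{q+1}Bv)=(\id-h^{q+1}vc)\,a+h^{2q+1}\bigl(v+hQ(v)\bigr),
\]
where $Q$ is polynomial in $v$ with coefficients in $\oo$. The right side equals $(\id-h^{q+1}vc)(a-h^{2q+1}\psi)$ provided that
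\[
v=-\psi-hQ(v)+h^{q+1}(c\psi)v.
\]
This equation is solved by iteration, because $h$ lies in the maximal ideal. The substitution $x\mapsto x+h^{q+1}Bv$, with the other variables fixed, is the required automorphism.
\end{proof}

\section{Antiflips of chains of rational curves}\label{sec:local}

In this section we describe all the $\qq$-Gorenstein deformations of certain toric surfaces by regluing their charts. An antiflip then amounts to moving one gluing map past the others.

\subsection{Gluing data}

Let $N$ be a lattice of rank two with dual $M$. Let $u_0,\dots,u_{\ell+1}$ be the primitive generators, in order, of the rays of a fan whose support is a strictly convex cone. Let $U$ be the toric surface of the fan, $A$ the affine toric surface of the support, and $D_i\subset U$ the curve of $u_i$. We write $\widehat U$ for the completion of $U$ along $D_1\cup\dots\cup D_\ell$.

We assume that each $\sigma_i=\cone(u_i,u_{i+1})$ is smooth or Wahl. Equivalently, there are primitive vectors $e_i\in N$ and $w_i\in M$ and an integer $n_i\geq1$ with
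\[
u_{i+1}=u_i+n_ie_i,\qquad w_i(e_i)=0,\qquad w_i(u_i)=n_i.
\]
The cone is smooth if $n_i=1$, and it is Wahl of index $n_i$ otherwise. When $\sigma_{i-1}$ and $\sigma_i$ are smooth we put $c_i=-D_i^2$, so that $u_{i-1}+u_{i+1}=c_iu_i$.

For $u\in N$, let $O_u\subset\Lambda[M]$ be spanned by the monomials $\chi^m$ with $m(u)\geq0$. Let $\partial_u$ be the derivation $\chi^m\mapsto m(u)\chi^m$. For $t\in\mathfrak m_\Lambda$ we consider the automorphism
\[
\mu_{i,t}\colon\Lambda[M]\to\Lambda[M],\qquad\chi^m\mapsto\chi^m(1+t\chi^{-w_i})^{-m(e_i)}.
\]
This is the formula of an algebraic mutation, as in \cite{ACGK12,Ilt12}.

\begin{lemma}\label{lem:chart}
The ring $O_{u_i}\cap\mu_{i,t}(O_{u_{i+1}})$ is the deformation \eqref{eq:wahl}, with $n=n_i$, of the affine chart of $\sigma_i$. Its restrictions to the open sets of the two rays are $O_{u_i}$ and $\mu_{i,t}(O_{u_{i+1}})$.
\end{lemma}

\begin{proof}
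Let $u^*,e^*$ be the basis dual to $u_i,e_i$. It spans a lattice $M'\supset M$ of index $n$, and $w_i=nu^*$. Put
\[
x=\chi^{e^*},\qquad z=\chi^{u^*},\qquad y=\mu_{i,t}(\chi^{nu^*-e^*})=(z^n+t)/x.
\]
These elements generate $\Lambda[x,y,z]/(xy-z^n-t)$. The invariants of the group dual to $M'/M$ give \eqref{eq:wahl}. After inverting $x$, respectively $y$, the invariants are $O_{u_i}$, respectively $\mu_{i,t}(O_{u_{i+1}})$. A flat deformation of a normal affine surface has depth two at closed points, so its ring is the intersection of these two localizations.
\end{proof}

\begin{definition}
A \emph{gluing datum} for $U$ over $\Lambda$ consists of elements $t_0,\dots,t_\ell\in\mathfrak m_\Lambda$ and of $\Lambda$-automorphisms $g_1,\dots,g_\ell$ of $\Lambda[M]$. We require that $g_i\equiv\id$ modulo $\mathfrak m_\Lambda$ and that $g_i(O_{u_i})=O_{u_i}$. Put $\mu_i=\mu_{i,t_i}$, $G_0=\id$ and $G_i=\mu_0g_1\mu_1\cdots\mu_{i-1}g_i$. The \emph{$i$-th chart} of the datum is the ring
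\[
G_i\bigl(O_{u_i}\cap\mu_i(O_{u_{i+1}})\bigr)\subset\Lambda[M].
\]
The \emph{total product} of the datum is $G=G_\ell\mu_\ell$.
\end{definition}

We have $G_i\mu_i(O_{u_{i+1}})=G_{i+1}(O_{u_{i+1}})$. By Lemma~\ref{lem:chart}, the charts glue to a $\qq$-Gorenstein deformation of $U$. Its blow-down to $A$ has depth two, so it can be computed away from the compact curves. Its ring is therefore
\begin{equation}\label{eq:blowdown}
O_{u_0}\cap G(O_{u_{\ell+1}}).
\end{equation}
In particular, \emph{the blow-down depends only on the total product}. A gluing datum over a base is a compatible system of data over its Artin quotients.

For $1\leq i\leq\ell$ consider the finite set
\[
M_i=\{m\in M\mid m(u_i)=1,\ m(u_{i-1})\geq1,\ m(u_{i+1})\geq1\}.
\]
Let $R(U)$ be the smooth base with a coordinate $t_i$ for each singular cone $\sigma_i$ and a coordinate $y_{i,m}$ for each $m\in M_i$. The \emph{universal datum} over $R(U)$ has $t_i=0$ for the smooth cones, and
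\[
g_i=\exp\Bigl(\sum_{m\in M_i}y_{i,m}\,\chi^{-m}\partial_{u_i}\Bigr).
\]

\begin{lemma}\label{lem:hull}
The universal datum makes $R(U)$ a hull of $\cD^{\QG}_{\widehat U}$.
\end{lemma}

\begin{proof}
The space of first order deformations is an extension of the sum of the local spaces $\cc$ of the singular points by $H^1(\widehat U,T)=H^1(U,T_U)$. By Lemma~\ref{lem:chart}, the $t_i$ are the local parameters. It remains to see that the directions $y_{i,m}$ give a basis of $H^1(U,T_U)$. For smooth toric surfaces compare \cite{Ilt11}.

There is an exact sequence $0\to\oo_U\otimes N\to T_U\to\bigoplus_i\cN_i\to0$, where $\cN_i$ is supported on $D_i$. On the open orbit of $D_i$, the sheaf $\cN_i$ has the basis $\chi^{-m}\partial_{u_i}$ with $m(u_i)=1$. Such a section extends over the point $D_i\cap D_{i\pm1}$ exactly when $m(u_{i\pm1})\leq0$. As $H^1(\oo_U)=H^2(\oo_U)=0$, we get $H^1(T_U)=\bigoplus_{i=1}^{\ell}H^1(\cN_i)$, and $H^1(\cN_i)$ has a basis indexed by $M_i$. The Kodaira--Spencer cocycle of $y_{i,m}$ is $\chi^{-m}\partial_{u_i}$ between the charts $i-1$ and $i$. It vanishes between the other consecutive charts. So it gives the corresponding basis vector.
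\end{proof}

\begin{lemma}\label{lem:curves}
Suppose that $\sigma_{i-1}$ and $\sigma_i$ are smooth and that $c_i\geq2$. Consider a gluing datum with $t_{i-1}=0$.
\begin{enumerate}
\item[\textnormal{(i)}] If $t_i=0$ and $g_i$ preserves the ideal of $O_{u_i}$ spanned by the $\chi^m$ with $m(u_i)>0$, then $D_i$ lifts.
\item[\textnormal{(ii)}] For the universal datum, $I_{D_i}=(y_{i,m}\mid m\in M_i)$, and $|M_i|=c_i-1$.
\item[\textnormal{(iii)}] If $g_i=\id$, then $I_{D_i}=(t_i)$ and $\delta_{D_i}=dt_i\otimes\kappa_p$, where $p=D_i\cap D_{i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the charts $i-1$ and $i$ are trivial deformations, and the constant liftings of $D_i$ agree on their overlap.

For (ii), part (i) shows that $I_{D_i}\subset(y_{i,m})_m$. By the proof of Lemma~\ref{lem:hull}, the set $M_i$ indexes a basis of $H^1(\cN_{D_i})$, and $\ker\delta_{D_i}$ is defined by the $dy_{i,m}$. Equality follows from Nakayama's lemma.

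For (iii), part (i) gives $I_{D_i}\subset(t_i)$. Use the coordinates $xy=z+t_i$ of Lemma~\ref{lem:chart}. The curve lifts to $\{z=0\}$ in the chart $i-1$ and to $\{y=0\}$ in the chart $i$. To first order these differ by $t_ix^{-1}\partial_y$. Here $x$ is a coordinate on $D_i$ at $p$, and $\partial_y$ generates the normal bundle near $p$. Hence the cocycle is a principal part with a simple pole at $p$, and its class is $t_i\kappa_p$. Applying this to the datum in which $t_i$ is an independent variable, we find that $I_{D_i}$ contains $t_i$ times a unit. The general case follows by base change.
\end{proof}

\subsection{The antiflip}

Fix $0\leq p<r\leq\ell$. Assume that $\sigma_p,\dots,\sigma_r$ are smooth, that $c_i\geq2$ for $p<i<r$, and that $c_r\geq3$. Put
\[
e=e_r=u_{r+1}-u_r,\qquad w=w_r,\qquad\theta(u)=u+w(u)e.
\]
Then $\theta$ is an orientation preserving automorphism of $N$, and $\theta(u_r)=u_{r+1}$. For $m\in M$ and $p<i\leq r$ we have
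\begin{equation}\label{eq:convex}
m(u_{i+1})-2m(u_i)+m(u_{i-1})=(c_i-2)\,m(u_i).
\end{equation}
So the sequence $m(u_i)$ is convex as long as it is nonnegative.

Write $\theta(u_i)=\alpha_iu_r+\beta_iu_{r+1}$. Then $(\alpha_r,\beta_r)=(0,1)$ and $(\alpha_{r-1},\beta_{r-1})=(1,c_r-2)$. By \eqref{eq:convex} we obtain
\begin{equation}\label{eq:positive}
\alpha_i\geq1,\qquad\beta_i\geq1,\qquad w(u_i)=\alpha_i+\beta_i\geq2\qquad\text{for }p\leq i<r.
\end{equation}
Thus the following rays are listed in order.

\begin{definition}\label{def:antiflip}
The \emph{antiflip} of $U$ along $D_{p+1},\dots,D_r$ is the toric surface $U^-\to A$ with rays
\[
u_0,\dots,u_p,\ \theta(u_p),\theta(u_{p+1}),\dots,\theta(u_{r-1}),\ u_{r+1},\dots,u_{\ell+1}.
\]
We write $D_i'$ for the curve of $\theta(u_i)$.
\end{definition}

The surfaces $U$ and $U^-$ have the same number of compact curves. The only new singular cone is $\cone(u_p,\theta(u_p))$, which is Wahl of index $w(u_p)$. We denote its local parameter by $t$. For $p<i<r$, the curve $D_i'$ lies in the smooth locus and has self-intersection $-c_i$. If $c_{r+1}$ is defined, it is replaced by $c_{r+1}+c_r-2$.

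\begin{example}\label{ex:single}
Let $U$ be the minimal resolution of $\frac1c(1,1)$, with $c\geq3$. Then $\theta(u_0)=u_1+(c-2)u_2$. The surface $U^-$ has one compact curve. It passes through the Wahl singularity of index $c-1$ whose chain is $[c+1,2,\dots,2]$.
\end{example}

\begin{proposition}\label{prop:antiflip}
There is a morphism $\Phi\colon R(U^-)\to R(U)$ such that the universal deformation of $\widehat U^-$ and the pullback of the universal deformation of $\widehat U$ have isomorphic blow-downs. It has the following properties.
\begin{enumerate}
\item[\textnormal{(i)}] At each singular point of $U$, the local parameter pulls back to a unit times the local parameter of the same point of $U^-$.
\item[\textnormal{(ii)}] If $i\geq r+2$ and $c_i\geq2$ is defined, then $\Phi^*I_{D_i}=I_{D_i}$ and $\delta_{D_i}\circ d\Phi=\delta_{D_i}$.
\item[\textnormal{(iii)}] We have $\Phi^*I_{D_r}=(t)$ and $\delta_{D_r}\circ d\Phi=dt\otimes\kappa_{D_r\cap D_{r+1}}$.
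\item[\textnormal{(iv)}] For $p<i<r$ we have $\Phi^*I_{D_i}\subset t^{\nu_i}I_{D_i'}$, where $\nu_i=\sum_{j=i+1}^r(c_j-2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We divide the proof into three steps.

\medskip
\emph{Step 1: the characters.}
Let $p\leq i<r$, and let $m'$ be a character which the universal datum of $U^-$ attaches to the ray $\theta(u_i)$. Put $m=m'\circ\theta$ and $\gamma=m(e)=m'(e)$, so that $m'=m-\gamma w$. We have $m(u_i)=1$ and $m(u_{i+1})\geq1$. By \eqref{eq:convex}, the sequence $m(u_j)$ is nondecreasing for $i\leq j\leq r+1$, and
\begin{equation}\label{eq:gamma}
\gamma=m(u_{r+1})-m(u_r)\geq\sum_{j=i+1}^r(c_j-2)=\nu_i\geq1.
\end{equation}
For $i=p$ this would give $m'(u_p)=1-\gamma w(u_p)<0$, which is not allowed. So no character is attached to $\theta(u_p)$.

Let $g_i'$ be the automorphism attached to $\theta(u_i)$ for $p<i<r$. The total product of the universal datum of $U^-$ is
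\begin{equation}\label{eq:word}
(\mu_0g_1\cdots g_p)\ \mu\ g'_{p+1}\cdots g'_{r-1}\ (g_{r+1}\mu_{r+1}\cdots\mu_\ell),
\end{equation}
where $\mu(\chi^m)=\chi^m(1+t\chi^{-w})^{-m(e)}$ and the brackets may be empty. Note that $\mu$ is also the automorphism $\mu_{r,t}$ of the smooth cone $\sigma_r$ of $U$.

\medskip
\emph{Step 2: conjugation.}
Put $\zeta=\chi^w+t$. Evaluating on monomials gives
\[
\mu\,\partial_{\theta(u)}\,\mu^{-1}=\partial_u+w(u)\,\chi^w\zeta^{-1}\partial_e,
\qquad\mu(\chi^{-m'})=\chi^{-m}\zeta^\gamma.
\]
Therefore
\begin{equation}\label{eq:conj}
\mu\,\bigl(\chi^{-m'}\partial_{\theta(u_i)}\bigr)\,\mu^{-1}
=\chi^{-m}\zeta^\gamma\,\partial_{u_i}+w(u_i)\,\chi^{w-m}\zeta^{\gamma-1}\,\partial_e.
\end{equation}
Both $\zeta$ and $\chi^{w-m}$ lie in $O_{u_i}$. Moreover $\gamma\geq1$ and $m(u_i)=1$. So the derivation \eqref{eq:conj} preserves $O_{u_i}$, and hence so does $\tilde g_i=\mu g_i'\mu^{-1}$.

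We define a gluing datum for $U$ over $R(U^-)$ as follows. We set $t_p=\dots=t_{r-1}=0$ and $t_r=t$. We take $g_i=\tilde g_i$ for $p<i<r$ and $g_r=\id$. All the other entries are those of the universal datum of $U^-$. The total product is again \eqref{eq:word}. By \eqref{eq:blowdown}, the two deformations have the same blow-down. Let $\Phi$ be a classifying morphism, which exists by Lemma~\ref{lem:hull}.

\medskip
\emph{Step 3: the curves.}
The two data have the same charts in the positions at most $p-1$ and at least $r+1$. This proves (i) and (ii). Part (iii) is Lemma~\ref{lem:curves}(iii).

For (iv), observe that $\zeta^\gamma-t^\gamma\in\chi^wO_{u_i}$. Hence \eqref{eq:conj} is the sum of $t^\gamma\chi^{-m}\partial_{u_i}$ and an element of $O_{u_i}\otimes N$. The coefficients of these derivations in $\log\tilde g_i$ generate $I_{D_i'}$, by Lemma~\ref{lem:curves}(ii). By \eqref{eq:gamma}, we get $\log\tilde g_i\in O_{u_i}\otimes N$ modulo $t^{\nu_i}I_{D_i'}$. Such a derivation preserves the ideal of $D_i$, and Lemma~\ref{lem:curves}(i) applies.
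\end{proof}

The factor $I_{D_i'}$ in (iv) allows us to iterate.

\begin{corollary}\label{cor:iterated}
Let $U\to A$ be the minimal resolution of a cyclic quotient singularity, with exceptional chain $D_1,\dots,D_\ell$. Let $\nu\geq1$, and let $b<r_1<\dots<r_s<\ell$ be indices with
\[
c_b\geq\nu+2,\qquad c_{r_j}\geq3,\qquad r_{j+1}\geq r_j+2.
\]
Then there is a proper birational toric morphism $U^-\to A$ such that $U^-$ has exactly $s$ singular points, all Wahl. Call their local parameters $t_1,\dots,t_s$. There is a morphism $\Phi\colon R(U^-)\to R(U)$, compatible with blow-downs, such that:
\begin{enumerate}
\item[\textnormal{(i)}] $\Phi^*I_{D_i}\subset\bigl((t_1\cdots t_s)^\nu\bigr)$ for $i<b$;
\item[\textnormal{(ii)}] $\Phi^*I_{D_{r_j}}=(t_j)$ and $\delta_{D_{r_j}}\circ d\Phi=dt_j\otimes\kappa_{z_j}$, where $z_j=D_{r_j}\cap D_{r_j+1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Perform $s$ antiflips, numbering the rays by their position each time. In the $j$-th one take $p=j-1$ and $r=r_j$. At that stage only the first $j-1$ cones are singular. The curves in the positions $j,\dots,\ell$ have self-intersection at most $-2$, and a neighborhood of $D_{r_j}$ has not yet been changed. So the antiflip is defined. Let $\Phi$ be the composite of the morphisms of Proposition~\ref{prop:antiflip}.

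Each step replaces the current copy of $D_1,\dots,D_b$ by a new copy with the same self-intersections. For the first $b-1$ of these curves, the exponent in part (iv) of the proposition is at least $c_b-2\geq\nu$. This gives (i). For (ii), use part (ii) of the proposition before the $j$-th step, part (iii) at that step, and part (i) afterwards.
\end{proof}

\section{Antiflips of rational surfaces}\label{sec:global}

Let $Y$ be a smooth projective rational surface. Suppose that it contains a chain of smooth rational curves of self-intersection at most $-2$, and let $Y\to\bar X$ be the contraction of the chain. The surface $\bar X$ is projective. We identify its completion at the singular point with the completion $\widehat A$ of an affine toric surface. The completion of $Y$ along the chain is then $\widehat U$, where $U\to A$ is the minimal resolution.

Let $U^-\to A$ be obtained from $U$ by a sequence of antiflips. It is the blow-up of an ideal supported at the singular point. Blowing up the same ideal on $\bar X$, we obtain a projective surface $X\to\bar X$ whose completion along the exceptional curves is $\widehat U^-$. It has only Wahl singularities and $\rho(X)=\rho(Y)$. Hence $K_X^2=K_Y^2$ by Noether's formula. The same construction applies to several disjoint chains at once.

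We abbreviate $R=R(U^-)$ and $R^+=R(U)$. We let $\Phi\colon R\to R^+$ be the composite of the morphisms of Proposition~\ref{prop:antiflip}.

\subsection{Equations for the deformation space}

Lemma~\ref{lem:glue}, applied to $Y$ and to $X$, gives equivalences
\begin{equation}\label{eq:fiberproducts}
\cD_Y\times_{\cD_{\widehat U}}R\ \simeq\ \cD_{\bar X}\times_{\cD_{\widehat A}}R\ \simeq\ \cD^{\QG}_X\times_{\cD^{\QG}_{\widehat U^-}}R.
\end{equation}
The last groupoid is smooth over $\cD^{\QG}_X$ by Lemma~\ref{lem:hull}.

\begin{lemma}\label{lem:rational}
The general fiber of every $\qq$-Gorenstein smoothing of $X$ is rational.
\end{lemma}

\begin{proof}
Complete the smoothing to a formal deformation over $\cc[[\tau]]$. By \eqref{eq:fiberproducts}, there is a formal deformation of $Y$ with the same blow-down to $\bar X$. The three surfaces have $H^2(\oo)=0$. So the three deformations and the two blow-down morphisms come from projective schemes over $\cc[[\tau]]$. The morphisms are birational, because they are isomorphisms at the generic point of the special fiber. The geometric generic fiber of the deformation of $Y$ is rational. Hence the irregularity and the plurigenera of the general fiber of the smoothing vanish, and Castelnuovo's criterion applies.
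\end{proof}

\begin{proposition}\label{prop:equations}
Let $S$ be a smooth base with a smooth morphism $S\to\cD_Y$. Then there are a base $H$, a smooth morphism $H\to S\times R$ and a morphism $f\colon H\to R^+$ with the following properties.
\begin{enumerate}
\item[\textnormal{(i)}] The deformations of $\widehat U$ over $H$ induced from $S$ and by $f$ are isomorphic.
\item[\textnormal{(ii)}] The closed subscheme $W\subset H$ on which $f$ agrees with $H\to R\xrightarrow{\Phi}R^+$ has a smooth morphism to $\cD_X^{\QG}$. The local parameters of this deformation are pulled back from $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mathcal F=S\times_{\cD_{\widehat U}}R$. Its objects are triples $(\sigma,\rho,\iota)$, where $\iota$ is an isomorphism between the deformations of $\widehat U$ given by $\sigma$ and by $\Phi(\rho)$. By \eqref{eq:fiberproducts} there is a smooth morphism $\mathcal F\to\cD_X^{\QG}$.

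Let $\Lambda_1$ be the ring of the universal first order $\qq$-Gorenstein deformation of $X$. Lift this deformation to $(\sigma_1,\rho_1,\iota_1)\in\mathcal F(\Lambda_1)$. Choose $H$ smooth over $S\times R$ and a closed embedding $\Spec\Lambda_1\subset H$ over $(\sigma_1,\rho_1)$. The morphism $R^+\to\cD_{\widehat U}$ is smooth. So the pair $(\Phi(\rho_1),\iota_1)$ extends to a morphism $f\colon H\to R^+$ together with an isomorphism $\iota_H$ as in (i). Restricting $\iota_H$ to $W$ gives morphisms $W\to\mathcal F\to\cD^{\QG}_X$. The composite is surjective on tangent spaces, since $\Spec\Lambda_1\subset W$.

Let $\Lambda\to\Lambda'$ be a small extension with kernel $J$. Take $x'\in W(\Lambda')$ and a lifting $\mathcal X$ to $\Lambda$ of its image in $\cD^{\QG}_X$. Then the image of $x'$ in $\mathcal F$ lifts to some $(\sigma,\rho,\iota)$. Choose a lifting $x\in H(\Lambda)$ of $x'$ over $(\sigma,\rho)$. The points $f(x)$ and $\Phi(\rho)$ of $R^+$ differ by an element of $T_{R^+}\otimes J$. The isomorphisms $\iota$ and $\iota_H$ agree over $\Lambda'$, so these two points define isomorphic liftings. As $R^+$ is a hull, the difference is zero. Hence $x\in W(\Lambda)$.

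The image of $x$ differs from $\mathcal X$ by an element of $T^1_{\QG,X}\otimes J$. We remove this difference by moving $x$ by an element of $T_W\otimes J$. This proves smoothness.
\end{proof}

\subsection{Degenerations over a given orbifold}

For the next proof we move a blown-up point into each singular point, as in \cite[Proposition~3.14]{Zun26}.

\begin{proof}[Proof of Theorem~\ref{ithm:models}]
Let $Y_0\to V$ be the minimal resolution. At each singular point choose formal toric coordinates, and denote the rays of the resolution by $u_0,\dots,u_r,e$. Let $Y\to Y_0$ be the blow-up of the $s$ points given by the cones $\cone(u_r,e)$. It inserts the ray $u_{r+1}=u_r+e$, and on $Y$ we have $c_r\geq3$. Let $X$ be obtained from $Y$ by one antiflip along each chain $D_1,\dots,D_r$. It has $s$ singular points and a birational morphism $\pi\colon X\to V$.

The exceptional curves of $\pi$ correspond to the rays $\theta(u_i)=(\alpha_i+\beta_i)u_r+\beta_ie$ with $0\leq i\leq r$. The log discrepancy over $V$ is the linear function which equals $1$ on $u_0$ and on $e$. It is positive on $u_r$, and $\beta_i\geq1$. So it exceeds $1$ on each $\theta(u_i)$. Thus $K_X-\pi^*K_V$ is effective.

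It remains to smooth $X$. Let $z,x$ be the toric coordinates of $\cone(u_r,e)$, with $D_r=\{z=0\}$. In $Y_0\times\Spf\cc[[\tau]]$, blow up the $s$ sections $\{x=0,\ z=-\tau\}$. The result is a deformation of $Y$ with the charts $xy=z+\tau$. Along each chain it is given by the gluing datum with $t_r=\tau$ and all other entries trivial. The datum for $U^-$ with $t=\tau$ and all other entries trivial has the same total product.

By \eqref{eq:blowdown} and Lemma~\ref{lem:glue}, we get a $\qq$-Gorenstein deformation of $X$ over $\cc[[\tau]]$ in which every local parameter equals $\tau$. Hence $t_1\cdots t_s$ is not nilpotent on $\Def^{\QG}(X)$. A curve germ on which it does not vanish identically gives a smoothing. Its general fiber is rational by Lemma~\ref{lem:rational}.
\end{proof}

\section{Line arrangements and universality}\label{sec:univ}

Throughout this section we fix an admissible germ, given by $a_1,\dots,a_k$, by $h_1,\dots,h_s$ and by $o\in\cc^d$. We may assume that the coefficients are integers. After an integral translation we may also assume that all the coordinates of $o$ are nonzero.

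Put $h=h_1\cdots h_s$. By the Nullstellensatz, some power $h^q$ with $q\geq1$ lies, locally at $o$, in the ideal of the $a_i$ and the $k\times k$ minors of $Da$. We set $\nu=2q+1$.

\subsection{The arrangement}

We need a version of Mn\"ev's theorem which keeps track of the number of equations, and not only of the scheme that they define. We therefore give the construction. It uses von Staudt's quadrangles, together with generic auxiliary variables as in \cite{Laf03,LV13}.

Let $f_1,\dots,f_{k+s}$ be the list $a_1,\dots,a_k,h_1,\dots,h_s$. Introduce variables $\xi_i,\eta_i$ for $1\leq i\leq d$, and write
\[
f_j(\xi-\eta)=P_j-Q_j.
\]
Here $P_j$ and $Q_j$ are nonempty ordered sums of monic monomials, with repetitions allowed. Introduce two more variables $\rho_j,\rho_j'$ for each $j$. Let $\mathcal L$ be the finite set consisting of the following polynomials:
\begin{itemize}
\item $0$, and all the monic monomials in $\xi,\eta$ up to a positive degree which bounds the degrees of all the $P_j$ and $Q_j$;
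\item $\rho_j$ plus any initial partial sum of $P_j$, and $\rho_j'$ plus any initial partial sum of $Q_j$, the empty sums included.
\end{itemize}
These polynomials remain pairwise distinct on the affine space $\{\xi-\eta=o\}$. Indeed, the monomials remain distinct by unique factorization, because $o_i\neq0$. A nonempty sum of them remains nonzero, because its part of top degree has positive coefficients. Choose a point $\tilde o$ of this affine space at which the members of $\mathcal L$ take pairwise distinct values.

Each member $\lambda_4$ of $\mathcal L$, other than $0$, $1$ and the variables, is obtained from earlier members by a \emph{defining relation}. This is either $\lambda_4=\lambda_1\lambda_2$ with $\lambda_1,\lambda_2$ nonconstant monomials, or $\lambda_4=\lambda_1+\lambda_2-\lambda_3$ with $\lambda_3=0$. We also consider $k+s$ \emph{closing relations} $\lambda_4=\lambda_1+\lambda_2-\lambda_3$, where
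\[
(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=(\rho_j+P_j,\ \rho_j',\ \rho_j,\ \rho_j'+Q_j).
\]
The difference of the two sides is $f_j(\xi-\eta)$, so the closing relations hold at $\tilde o$.

On the line at infinity $L_\infty\subset\pp^2$ we mark the \emph{slope points}. They are the vertical direction $p_\infty$ and the directions $p_\lambda$ of slope $\lambda(\tilde o)$ for $\lambda\in\mathcal L$. To each relation we attach a quadrangle $ABCD$ with $A=(0,0)$, according to the following table evaluated at $\tilde o$.
\[
\begin{array}{c|ccc|cccccc}
 &B&C&D&AB&AC&BC&AD&BD&CD\\ \hline
\text{sum}&(1,\lambda_3)&(1,\lambda_1)&(0,\lambda_3-\lambda_2)&\lambda_3&\lambda_1&\infty&\infty&\lambda_2&\lambda_1+\lambda_2-\lambda_3\\
\text{product}&(1,1)&(1,\lambda_1)&(1-\lambda_2^{-1},0)&1&\lambda_1&\infty&0&\lambda_2&\lambda_1\lambda_2
\end{array}
\]
The last six columns give the slopes of the sides. We have $\lambda_3\neq\lambda_1,\lambda_2$ in a sum and $\lambda_1,\lambda_2\neq0,1$ in a product. So no three vertices are collinear. Each side passes through a slope point, and $CD$ passes through $p_{\lambda_4}$.

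Translate the quadrangles independently by general vectors. Then all the sides are distinct. An affine point on three or more sides is a vertex, and it lies only on the three sides of its own quadrangle through it.

Let $L_j$ be the side $CD$ in the closing relation of $h_j$. We call $L_1,\dots,L_s$ the \emph{special lines}. The other sides and $L_\infty$ are the \emph{ordinary lines}. List the ordinary lines in any order, followed by $L_1,\dots,L_s$. After each line of this list insert a general line, called a \emph{connector}. The connector just before $L_1$ is the \emph{buffer}.

We now blow up the following points of $\pp^2$:
\begin{itemize}
\item the slope points, the vertices, and two general points on each connector;
\item all the other intersection points of the lines, except those of two consecutive lines of the list;
\item further general points on the lines, so that each line contains at least $4$ blown-up points and the buffer contains at least $\nu+3$.
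\end{itemize}
The points in the last two items are called \emph{auxiliary}. Each of them lies on one or two lines. Let $Y$ be the resulting surface. The strict transforms of the lines form a chain $D_1,\dots,D_\ell$ with $c_i=-D_i^2\geq3$. It satisfies the hypotheses of Corollary~\ref{cor:iterated}, where $D_b$ is the buffer and $D_{r_j}$ is $L_j$.

\subsection{The incidence functions}

Let $S$ be the completion of a power of $\pp^2$ at the tuple of blown-up points. Every deformation of $Y$ is a blow-up of a deformation of $\pp^2$, since $(-1)$-curves lift and can be contracted in families. Thus $S\to\cD_Y$ is smooth; compare \cite[Section~3]{Vak06}.

Each line has two \emph{base points}. They are $p_0$ and $p_\infty$ on $L_\infty$, the two vertices on a side, and the two points of the first item on a connector. For every other blown-up point of the line, its \emph{incidence function} is the determinant which expresses its collinearity with the base points. The $c_i-1$ incidence functions of a line have independent differentials, and they generate $I_{D_i}\subset\oo_S$.

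We sort the incidence functions into three groups. The \emph{auxiliary functions} are those of the auxiliary points. The \emph{closing functions} $\varepsilon_1,\dots,\varepsilon_{k+s}$ express that $p_{\lambda_4}$ lies on $CD$ in the closing relations. All the others are \emph{defining functions}. Only the auxiliary functions depend on the auxiliary points. The defining functions and $\varepsilon_1,\dots,\varepsilon_k$ belong to ordinary lines. The functions of $L_j$ are $\varepsilon_{k+j}$ and $c_{r_j}-2$ auxiliary ones.

\begin{lemma}\label{lem:mnev}
There is a morphism $x=(x_1,\dots,x_d)\colon S\to(\cc^d,o)$ such that:
\begin{enumerate}
\item[\textnormal{(i)}] the defining functions, the auxiliary functions and $x_1,\dots,x_d$ have independent differentials;
\item[\textnormal{(ii)}] modulo the defining functions, $\varepsilon_j$ is a unit times $f_j(x)$.
\end{enumerate}
\end{lemma}

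\begin{proof}
Forget the auxiliary points for the moment. The defining functions of $L_\infty$ place the slope points on a line, and they are independent. On their zero locus the slopes are well defined, as cross ratios with $p_0,p_1,p_\infty$. We take the slopes of the variables $\xi,\eta,\rho,\rho'$ as free coordinates.

Now treat the quadrangles in the order of their relations, with the closing ones last. The vertex $A$ is free, and the function of $AB$ puts $B$ on a given line. The functions of $AC$ and $BC$ determine $C$ as a transversal intersection. Those of $AD$ and $BD$ determine $D$ in the same way. The quadrangle is then the one in the table, up to translation and scaling. So the slope of $CD$ is given by the last column.

For a defining relation, the sixth function determines the new slope $\lambda_4$. Thus each defining function eliminates one new coordinate. On their common zero locus, the slope of $p_\lambda$ is the polynomial $\lambda$. For a closing relation, the sixth function is a unit times the difference between the slope of $CD$ and $\lambda_4$. This difference is $f_j(\xi-\eta)$.

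Let $x$ be an extension of $\xi-\eta$ which does not involve the auxiliary points. This proves (ii). The one or two functions of an auxiliary point are independent with respect to the two coordinates of that point, and no other function involves those coordinates. This proves (i).
\end{proof}

\subsection{Realization of admissible germs}

\begin{theorem}\label{thm:realize}
Let $X$ be obtained from $Y$ by the antiflips of Corollary~\ref{cor:iterated}. Then $X$ is a Wahl degeneration of a rational surface with $s$ singular points, and $(\Def^{\QG}(X);\Delta_1,\dots,\Delta_s)$ has the type of the given admissible germ.
\end{theorem}

\begin{proof}
Take $H$, $f$ and $W$ as in Proposition~\ref{prop:equations}, and put $\tau=t_1\cdots t_s$. We regard functions on $S$ and on $R$ as functions on $H$. We compute $W$ in four steps.

\medskip
\emph{Step 1: the equations.}
The subscheme $W$ is defined by the equations $f^*y_{i,m}=\Phi^*y_{i,m}$. For a fixed $i$, the $c_i-1$ functions $f^*y_{i,m}$ generate the ideal $I_{D_i}\oo_H$ coming from $S$, by Lemma~\ref{lem:curves}(ii). The $c_i-1$ incidence functions of the line are a minimal system of generators of the same ideal. So the two systems differ by an invertible matrix over $\oo_H$.

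Multiplying by these matrices, we present $W$ by exactly one equation
\[
\varepsilon=\beta_\varepsilon,\qquad\beta_\varepsilon\in(\Phi^*I_{D_i})\,\oo_H,
\]
for each incidence function $\varepsilon$ of each line $D_i$. By Corollary~\ref{cor:iterated}, we have $\beta_\varepsilon\in(\tau^\nu)$ for an ordinary line and $\beta_\varepsilon\in(t_j)$ for $L_j$. In every case, the differential of $\beta_\varepsilon$ at the origin comes from $R$.

\medskip
\emph{Step 2: the special lines.}
Let $\varepsilon=\varepsilon_{k+j}$ and $D=D_{r_j}$. We claim that $\beta_\varepsilon$ is a unit times $t_j$.

The functions $\varepsilon$ and $\beta_\varepsilon$ are the same linear combination of the $f^*y_{r_j,m}$ and of the $\Phi^*y_{r_j,m}$, respectively. The differentials $dy_{r_j,m}$ factor through $\delta_D$. Hence there is a linear form $\lambda$ on $H^1(\cN_D)$ with
\[
d\varepsilon=\lambda\circ\delta_D\ \text{ on }T_S,\qquad
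d\beta_\varepsilon=\lambda\circ\delta_D\circ d\Phi=\lambda(\kappa_{z_j})\,dt_j.
\]
The form $\lambda$ is nonzero because $d\varepsilon\neq0$.

Let $p$ be an auxiliary point of $L_j$, and move only $p$, transversally to $L_j$. The obstruction to lifting $D$ is nonzero. Its image in $H^1(\cN_D(p))$ vanishes, since the deformation becomes trivial when the exceptional curve over $p$ is contracted. So the obstruction is $\kappa_p$. As $\varepsilon$ does not depend on $p$, we get $\lambda(\kappa_p)=0$. There are $c_{r_j}-2$ such points, all different from the node $z_j$. By \eqref{eq:vandermonde} we conclude that $\lambda(\kappa_{z_j})\neq0$. This proves the claim.

\medskip
\emph{Step 3: elimination.}
Let $H_1\subset H$ be cut out by the equations of the defining and auxiliary functions. Recall that $H\to S\times R$ is smooth. By Lemma~\ref{lem:mnev}(i) and Step~1, the base $H_1$ is smooth, and $x_1-o_1,\dots,x_d-o_d,t_1,\dots,t_s$ are part of a coordinate system on it. On $H_1$ the defining functions lie in $(\tau^\nu)$. By Lemma~\ref{lem:mnev}(ii) and Step~2, the remaining equations take the form
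\[
a_i(x)=\tau^\nu\psi_i\quad(1\leq i\leq k),\qquad h_j(x)=\omega_jt_j\quad(1\leq j\leq s),
\]
where the $\omega_j$ are units. In the second group we absorbed a multiple of $\tau^\nu$ into $\omega_jt_j$, which is possible since $\nu\geq2$.

The second group defines a smooth base $H_2\subset H_1$, on which $x-o$ is still part of a coordinate system. On $H_2$ we have $(t_j)=(h_j(x))$. After changing the $\psi_i$ by units we obtain
\[
W=\{a_i(x)=h(x)^{\nu}\psi_i\ \text{ for }1\leq i\leq k\}\subset H_2.
\]

\medskip
\emph{Step 4: removal of the error terms.}
By Lemma~\ref{lem:tougeron}, an automorphism of $H_2$ identifies $W$ with $\{a(x)=0\}$. It is congruent to the identity modulo $h^2$, so it preserves each ideal $(h_j)$. Hence $W$, marked by $t_1,\dots,t_s$, is the completion of the product of the given marked germ with a smooth germ.

On the other hand, $W$ is smooth over $\cD^{\QG}_X$. So it is also the completion of the product of $(\Def^{\QG}(X);\Delta_1,\dots,\Delta_s)$ with a smooth germ. By Artin approximation \cite{Art68}, marked germs with isomorphic completions are isomorphic. This proves the assertion on the type.

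Finally, $h$ is not nilpotent on $Z$. So $\tau$ is not nilpotent on $\Def^{\QG}(X)$, and $X$ has a $\qq$-Gorenstein smoothing. Its general fiber is rational by Lemma~\ref{lem:rational}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:murphy}]
In each case we exhibit an admissible germ and apply Theorem~\ref{thm:realize}.

(i) Let $Z_0\subset\mathbb A^d_\qq$ be reduced of pure codimension $k$. Let $a_1,\dots,a_k$ be general rational linear combinations of generators of its ideal. Their differentials are independent at the generic points of $Z_0$. So $Z=\{a=0\}$ coincides with $Z_0$ near those points. Choose a polynomial $h_0$ over $\qq$ which vanishes on the other components of $Z$ and on the locus of $Z$ where $Da$ has rank less than $k$, but on no component of $Z_0$. Then $Z\times\cc$, marked by $h_1=x_{d+1}h_0$, is admissible at $(o,0)$ for every complex point $o$ of $Z_0$. The closure of the complement of the boundary is $Z_0\times\cc$.

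(ii) Embed the given singularity with positive codimension in an affine space. Take $k=0$, and let $h_1,\dots,h_s$ be nonzero generators of its ideal.

(iii) Take $Z=\{x_1x_2=0\}$ and $h_1=x_1$. Then $\Def^{\QG}(X)$ has an irreducible component contained in $\Delta_1$. The family is versal at nearby points. At a general point of this component the whole base lies in $\Delta_1$, so the fiber has no $\qq$-Gorenstein smoothing.
\end{proof}

\begin{example}
For $Z=\{x_1^2x_2=0\}$ and $h_1=x_1$, we get a degeneration whose deformation space has a generically nonreduced component. For $Z=\cc$ and $h_1=x_1^n$, the deformation space is smooth, but the local parameter vanishes to an order divisible by $n$ in every $\qq$-Gorenstein smoothing. For Hirzebruch surfaces these orders can be prescribed freely, by Theorem~\ref{ithm:range}(i).
\end{example}

\begin{remark}
Let $B\subset X$ be a general member of a sufficiently ample linear system. Then $(X,B)$ is a stable pair. Its $\qq$-Gorenstein deformation space is smooth over $\Def^{\QG}(X)$, because $H^1(B,\oo_B(B))=0$. Thus all admissible germs also occur on moduli stacks of stable pairs, as the boundary of a smooth open substack which parametrizes curves on smooth rational surfaces.
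\end{remark}

\section{Constraints on the deformation spaces}\label{sec:constraints}

\subsection{Necessity of admissibility}

\begin{proposition}\label{prop:necessary}
Let $X$ be a Wahl degeneration of a rational surface with $s$ singular points. Then $(\Def^{\QG}(X);\Delta_1,\dots,\Delta_s)$ has the type of an admissible germ.
\end{proposition}

\begin{proof}
We have $H^1(\oo_X)=H^2(\oo_X)=0$. Let $\phi\colon\tilde X\to X$ be the minimal resolution, with reduced exceptional divisor $E=\sum E_i$ and $E_i^2=-e_i$. The toric description in the proof of Lemma~\ref{lem:hull} gives $\phi_*T_{\tilde X}(-\log E)=T_X$ and $R^1\phi_*T_{\tilde X}(-\log E)=0$. By Riemann--Roch and Subsection~\ref{ss:wahl},
\begin{equation}\label{eq:chi}
\chi(T_X)=2K_{\tilde X}^2-10+\sum(e_i-1)=2K_X^2-10+s.
\end{equation}

Embed $X$ by a sufficiently ample complete linear system, and let $g$ be the dimension of the projective linear group. Embedded $\qq$-Gorenstein families are parametrized by a scheme $Z$ of finite type over $\qq$, see \cite{Hac04,Kol23}. Its germ at $o=[X]$ is smooth over $\Def^{\QG}(X)$, of relative dimension $g-h^0(T_X)$.

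After an \'etale base change over $\qq$ we may separate the singular points. The boundary divisors are then defined over $\qq$, by their description after \eqref{eq:wahl}. The minimal number of generators of an ideal is unchanged by flat local extensions. So each boundary divisor is locally given by one polynomial $h_j$ over $\qq$. Likewise, we may embed $Z$ locally in $\mathbb A^d_\qq$ and choose polynomials $a_1,\dots,a_k$ over $\qq$ which generate its analytic ideal at $o$ minimally.

The number $d-k$ does not depend on the embedding, and it is additive for products with smooth germs. By \eqref{eq:locglob} and \eqref{eq:chi},
\[
d-k\ \geq\ g-h^0(T_X)+\dim T^1_{\QG,X}-\dim T^2_{\QG,X}=g+10-2K_X^2.
\]

Let $X'$ be a smooth fiber near $X$. All the $\qq$-Gorenstein smoothings of $X$ are diffeomorphic \cite{Man01}, and a complex surface diffeomorphic to a rational surface is rational \cite{FQ95}. So $X'$ is rational and $H^2(T_{X'})=0$. Hence $Z$ is smooth at $[X']$, of dimension $g-\chi(T_{X'})=g+10-2K_X^2\leq d-k$. It follows that $Da$ has rank $k$ at $[X']$. Since $X$ is smoothable, $h_1\cdots h_s$ is not nilpotent.
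\end{proof}

Theorem~\ref{thm:realize} and Proposition~\ref{prop:necessary} together prove Theorem~\ref{ithm:main}.

\subsection{The sign of the canonical class}

\begin{proof}[Proof of Theorem~\ref{ithm:range}]
By Serre duality, $H^2(X,T_X)$ is dual to the space of sections of $\Omega^1\otimes\omega$ on the smooth locus of $X$. If $X\to X'$ is a birational morphism of normal surfaces, this space injects into the corresponding space of $X'$.

(i) If $K_X$ is not pseudo-effective, the minimal model program gives a morphism $X\to X'$, where $X'$ is a log del Pezzo surface or is fibered in rational curves. In the first case $H^2(T_{X'})=0$ by the proof of \cite[Proposition~3.1]{HP10}. In the second case $\Omega^1\otimes\omega$ restricts to $\oo(-2)\oplus\oo(-4)$ on a general fiber, so it has no sections. Thus $H^2(T_X)=0$, and the first assertion follows from \eqref{eq:locglob}.

If $K_X^2\geq0$, the smooth fibers have $h^0(-K)\geq K^2+1>0$. Taking a limit gives an effective divisor in $|-K_X|$. It is nonzero because $h^0(K_X)=0$. So $K_X$ is not pseudo-effective.

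(ii) Let $Y$ be the blow-up of $\pp^2$ at the ten nodes of a rational nodal sextic. The strict transform $C$ of the sextic satisfies $C^2=-4$ and $C\sim-2K_Y$. Its contraction $\bar X$ has $2K_{\bar X}\sim0$. Let $\pi\colon X\to\bar X$ be the antiflip along $C$, with exceptional curve $\Gamma$. By Example~\ref{ex:single}, the surface $X$ has one singular point, of index $3$. The ray of $\Gamma$ is $u_1+2u_2$, which has log discrepancy $\frac52$ over $\bar X$. Hence $K_X\sim_\qq\frac32\Gamma$, and $K_X^2=K_Y^2=-1$.

The double cover of $Y$ branched along $C$ is a K3 surface, on which $C$ becomes a $(-2)$-curve. A section of $\Omega^1\otimes\omega$ on $Y\setminus C$ pulls back to a $1$-form on the complement of this curve. Forms on the smooth locus of a quotient singularity extend to its resolution, and a K3 surface has no nonzero $1$-forms. So $H^2(T_X)=0$, and $X$ has a $\qq$-Gorenstein smoothing. The general fiber is rational by Lemma~\ref{lem:rational}. Blowing up disjoint sections through smooth points of $X$ gives examples for every $d\leq-1$.

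For these surfaces $K_X\cdot L>0$ for every ample line bundle $L$. In particular $|-nK_X|=\emptyset$ for $n>0$. The number $K\cdot L$ is determined by the Hilbert polynomial, so it is constant in a flat polarized family of normal surfaces. It is negative on a toric surface. Hence $X$ has no toric degeneration.
\end{proof}

\end{document}
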